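# The optimal exponents in the Yao–Yao theorem and in Pach's selection theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yao and Yao proved that a measure on $\mathbb R^d$ can be cut into $2^d$ convex cells of equal measure so that every hyperplane avoids a cell. We prove that the optimal number of cells is $2^{d/2+o(d)}$. More generally, the number of cells needed for every hyperplane to avoid $k$ of them is $(1+k^{2/d})^{d/2}e^{o(d)}$, uniformly in $k$. This solves Bárány's problem on separating points by hyperplanes up to subexponential factors. We also prove that the constant in Pach's selection theorem is $d^{-d/2}e^{O(d)}$.

## 1. Introduction

A finite Borel measure on an affine space is *diffuse* if it vanishes on every hyperplane of that space. A *convex partition* is a finite cover by closed convex cells with disjoint interiors. It is an *equipartition* if the cells have equal measure. A hyperplane *avoids* a cell if it misses its interior.

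Let $N_d(k)$ be the least $N$ such that every diffuse probability measure on $\mathbb R^d$ has an equipartition into $N$ cells in which every hyperplane avoids at least $k$ cells.

Yao and Yao [YY] proved $N_d(1)\le 2^d$ for measures with a positive continuous density. Lehec [L] gave a constructive proof valid for all diffuse measures. For measures with well-behaved densities, Roldán-Pensado and Soberón [RS] proved $N_d(2)\le 3\cdot2^{d-1}$, and Manta and Soberón [MS] proved $N_d(k)\le (k+1)2^{d-1}$. In the other direction, [RS] proved that $N_d(1)$ is at least a constant times $2^{d/2}$. Determining $N_d(k)$ is posed as an open problem in [MS]. To my knowledge, the bound $N_d(1)\le2^d$ has not been improved since 1985.

**Theorem 1.** *There is an absolute constant $C$ such that, with $\Lambda_d=\exp(Cd^{3/4}\log^2d)$, for all $d\ge2$ and $k\ge1$,*
$$(1+k^{2/d})^{d/2}\ \le\ N_d(k)\ \le\ \Lambda_d\,(1+k^{2/d})^{d/2}.$$
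*The required equipartition exists for every integer $N$ that is at least the right-hand side. In particular, $N_d(1)=2^{d/2+o(d)}$.*

The upper bound is the new part. The lower bound is the spherical cap argument of [RS]. As an example, with the $2^d$ cells of Yao and Yao one can make every hyperplane avoid $3^{d/2-o(d)}$ cells instead of one.

Alon, Pach, Pinchasi, Radoičić and Sharir [APPRS] deduced from the Yao–Yao theorem that any two finite sets of vectors have subsets of density $2^{-d-1}$ between which the inner product has constant sign. This underlies their Ramsey theorem for semialgebraic graphs. It is also the standard bound for monochromatic rectangles in matrices of sign-rank $d$; see [BHKR]. Bárány asked, in terms of points and hyperplanes, for all attainable pairs of densities; see [RS].

**Corollary 2.** *Let $d\ge2$ and let $\alpha,\beta>0$ satisfy $\alpha^{2/d}+\beta^{2/d}\le1$. Any finite multisets $X,Y\subset\mathbb R^d$ have sub-multisets with*
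$$|X'|\ge \frac{\alpha|X|}{6\Lambda_d},\qquad |Y'|\ge\frac{\beta|Y|}{6\Lambda_d},$$
*such that either $\langle x,y\rangle\ge0$ on all of $X'\times Y'$, or $\langle x,y\rangle<0$ on all of $X'\times Y'$.*

By the cap bound of [RS], this trade-off is optimal up to subexponential factors. In particular, $2^{-d-1}$ improves to the optimal $2^{-d/2-o(d)}$.

Our second theorem concerns the analogous selection problem for $d+1$ sets. Pach [P] proved that there is $c_d>0$ with the following property. Any finite sets $X_1,\dots,X_{d+1}\subset\mathbb R^d$ have subsets $Y_i$ with $|Y_i|\ge c_d|X_i|$ such that all *rainbow simplices* $\operatorname{conv}(y_1,\dots,y_{d+1})$, $y_i\in Y_i$, share a point. For the optimal $c_d$, the best bounds I know of are
$$2^{-O(d^2\log d)}\le c_d\le e^{-(1/2-o(1))d\log d}.$$
The lower bound is due to Fox, Pach and Suk [FPS], and the upper bound to Karasev, Kynčl, Paták, Patáková and Tancer [KKPPT].

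**Theorem 3.** *There is an absolute constant $C$ such that $(Cd)^{-d/2}\le c_d\le (d/C)^{-d/2}$ for all $d\ge1$.*

The proof also gives the bound $(Cd)^{-d/2}$ in the same-type lemma for $d+1$ sets. For earlier bounds in that lemma see [FPS, BV].

### Method

We first fix a distribution of hyperplanes. We represent points and hyperplanes by vectors $x,y\in\mathbb R^n$, where $n=d+1$, and compare the mean of $\langle x,y\rangle$ with a linearly invariant measure of its fluctuation.

For Gaussian vectors, shrinking the two variances by factors $P$ and $Q$ costs factors $P^{n/2}$ and $Q^{n/2}$ in mass. It creates a mean $\sqrt{(1-P)(1-Q)}$ and leaves a fluctuation $\sqrt{PQ}$. The mean wins when $P+Q<1$.

We show that arbitrary measures do at least as well, by localizing both with the same Brownian motion. After each short time interval, optimal transport replaces the random decomposition of the point measure by a convex partition. Finally, minimax and sampling pass from a random hyperplane to all hyperplanes.

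The borrowed tools are stochastic localization [E, LV], radial isotropic position [F], power diagrams with prescribed masses [AHA], and double sampling [HW]. Reweighting a low-rank matrix towards rank one appears in [BKS]. Our dichotomy between passing to a subset and splitting as in the Gaussian case is in the spirit of [AR].

Theorem 3 combines radial isotropic position with Gurvits's inequality [G]. In [BHKR], radial isotropic position was used to find $d$ subsets of density $d^{-O(d)}$ of a single set, such that every linear hyperplane avoids one of them.

**Notation.** Throughout, $n=d+1$, $\mathbb B$ is the closed unit ball, $|\mu|$ is the total mass of $\mu$, and implied constants are absolute. In Sections 3–5, $n$ is sufficiently large and
$$\eta=n^{-1/4},\qquad p=n^{-1/2},\qquad \delta=n^{-3},\qquad \rho=n^{1/4}\log n .$$

## 2. Two tools

**Lemma 4 (radial isotropic position).** *Let $\mu$ be a diffuse probability measure on $\mathbb R^d$. There is $T\in GL_n$ such that $\xi(x)=T(x,1)/|T(x,1)|$ satisfies $\int\xi\xi^\top d\mu=I/n$.*

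*Proof.* Let $\sigma$ be the law of $(x,1)/|(x,1)|$. It vanishes on great subspheres. By compactness there is $\varepsilon\in(0,1)$ with $\sigma\{|\langle z,e\rangle|<\varepsilon\}\le1/(2n)$ for all unit vectors $e$.

Suppose $\det T=1$ and $\|T\|=s$. For unit vectors $z$ we have $|Tz|\ge s^{1-n}$, and also $|Tz|\ge s|\langle z,e\rangle|$ for a suitable fixed $e$. Hence
$$\int\log|Tz|\,d\sigma\ge\log\varepsilon+\tfrac12\log s.$$
So this integral attains its minimum on $SL_n$. Differentiating at the minimum gives $\int\langle H\xi,\xi\rangle\,d\mu=0$ for all traceless $H$. ∎

Let $\ell_1,\dots,\ell_M$ be affine functions on an affine space $V$, with distinct linear parts. For $h\in[-\infty,\infty)^M$, not identically $-\infty$, put
$$C_j(h)=\{x\in V:\ \ell_j(x)+h_j=\max_i(\ell_i(x)+h_i)\}.$$
We call this convex partition a *diagram*.

**Lemma 5.** *Let $\lambda\neq0$ be a diffuse measure on $V$.*

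1. *If $m_j\ge0$ and $\sum m_j=|\lambda|$, there is $h$ with $\lambda(C_j(h))=m_j$ for all $j$, and $C_j(h)=\emptyset$ whenever $m_j=0$.*
2. *If $|\lambda|$ is a multiple of $1/N$, there is $h$ such that the mass of every nonempty $C_j(h)$ is a positive multiple of $1/N$, and $\lambda(C_j(0)\setminus C_j(h))\le M/N$ for all $j$.*

*Proof.* (1) Set $h_j=-\infty$ when $m_j=0$, and discard these indices. Consider the convex function
$$h\mapsto\int\big[\max_j(\ell_j+h_j)-\max_j\ell_j\big]d\lambda-\sum_j m_jh_j.$$
Its partial derivatives are $\lambda(C_j(h))-m_j$. It is unchanged when a constant is added to all $h_j$. If $\max h_j=0$ and $\min h_j=-s\to-\infty$, the integral is $o(s)$ by dominated convergence, while $-\sum m_jh_j\ge s\min m_j$. So the function has a minimum, which is the required $h$.

(2) Choose nonnegative multiples $m_j$ of $1/N$ with sum $|\lambda|$ and $|m_j-\lambda(C_j(0))|\le1/N$, and apply (1). Relabel so that $h_1\ge\dots\ge h_M$. Put $U_j=\bigcup_{i\le j}C_i(0)$ and $U_j'=\bigcup_{i\le j}C_i(h)$. The ordering gives $U_j\subset U'_j$. Hence, up to a null set, $C_j(0)\setminus C_j(h)\subset U'_{j-1}\setminus U_{j-1}$. The latter set has mass at most $M/N$. ∎

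## 3. Pairs of measures and their margin

For positive semidefinite $n\times n$ matrices $A,B$, put
$$F(A,B)=\inf_{T\in GL_n}\tfrac12\big(\operatorname{tr}TAT^\top+\operatorname{tr}T^{-\top}BT^{-1}\big).$$
This is monotone in each argument, and $F(sA,sB)=sF(A,B)$. Moreover,
$$F(A,B)^2\le\operatorname{tr}A\,\operatorname{tr}B,\qquad F(A,B)^2\le n\operatorname{tr}(AB).\tag{1}$$
For the first inequality, take $T$ scalar. For the second, suppose first that $A,B$ are invertible. Put $S=A^{1/2}BA^{1/2}$ and $T=S^{1/4}A^{-1/2}$. Both traces then equal $\operatorname{tr}S^{1/2}\le\sqrt{n\operatorname{tr}S}$. The general case follows by monotonicity, after adding $\varepsilon I$ to both matrices.

Fix an affine hyperplane $V\subset\mathbb R^n$. A *pair* $(\mu,\nu)$ consists of two nonzero finite measures on $\mathbb B\subset\mathbb R^n$, where $\mu$ is a diffuse measure on $V$. A *subpair* is a pair $(\mu',\nu')$ with $\mu'\le\mu$ and $\nu'\le\nu$. It is an *$\varepsilon$-subpair* if also $|\mu'|\ge\varepsilon|\mu|$ and $|\nu'|\ge\varepsilon|\nu|$.

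Means, covariances and probabilities refer to the normalized measures. If the means are $a,b$ and the covariances are $A,B$, define
$$c(\mu,\nu)=\langle a,b\rangle,\qquad F(\mu,\nu)=F(A,B),\qquad G_w=c-wF\quad(w>0).$$
We call $G_w$ the *margin*. Note that $F\le1$ and $G_w\le1$.

The first lemma replaces variances by pointwise bounds.

**Lemma 6.** *Let $0<w\le2$ and $g=G_w(\mu,\nu)\ge1/(8n)$. There are a $\delta^3$-subpair $(\mu',\nu')$, a number $\gamma\in(0,1]$, and maps*
$$u(x)=\gamma^{-1/2}T(x-x_0),\qquad v(y)=\gamma^{-1/2}T^{-\top}(y-y_0),$$
*such that $|u|\le1$ $\mu'$-a.e., $|v|\le1$ $\nu'$-a.e., and $c(\mu',\nu')-w\gamma\ge g-14\delta$.*

*Proof.* Let $x_0,y_0$ be the means, and let $T$ attain $F$ to within $\delta$. Round $|T(x-x_0)|^2$ and $|T^{-\top}(y-y_0)|^2$ up to positive multiples $r(x)$ and $s(y)$ of $\delta$. Then $\mathbb E(r+s)/2\le F+2\delta\le2$.

Let $\mu_r,\nu_s$ be the restrictions to the level sets of $r$ and $s$. For independent $x,y$, the random variable
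$$Z=c(\mu_r,\nu_s)-w(r+s)/2$$
is at most $1$ and has mean at least $g-4\delta$.

By Markov's inequality, $r>1/\delta$ has probability at most $4\delta$. There are at most $\delta^{-2}$ other levels. Hence the levels of $r$ of probability below $\delta^3$ have total probability at most $5\delta$, and likewise for $s$. So some two levels, each of probability at least $\delta^3$, have $Z\ge g-14\delta$.

Replace $T$ by $(s/r)^{1/4}T$ and put $\gamma=\sqrt{rs}\le(r+s)/2$. If this $\gamma$ exceeds $1$, use instead $T=I$, $x_0=y_0=0$ and $\gamma=1$. ∎

Next we show that a positive margin with $w\ge1+\eta$ gives a polyhedron avoided by many hyperplanes.

**Lemma 7.** *For every probability measure on $\mathbb B$, some intersection of at most $e^{\sqrt n}$ closed half-spaces has measure at least $1/2$ and lies in $\sqrt{1+\eta}\,\mathbb B$.*

*Proof.* Let $m=\lfloor e^{\sqrt n}\rfloor$. Let $\Psi$ be the standard Gaussian tail function, and define $s$ by $\Psi(s)=1/(4m)$. Then $s^2\ge\sqrt n$.

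Take independent standard Gaussian vectors $\Gamma_1,\dots,\Gamma_m$, and put $S=\bigcap_j\{\langle\Gamma_j,x\rangle\le s\}$. Each point of $\mathbb B$ lies outside $S$ with probability at most $1/4$. So $S$ has measure at least $1/2$ with probability at least $1/2$.

Take a $1/n$-net, of size at most $(5n)^n$, of the sphere of radius $\sqrt{1+\eta}\ge1+\eta/3$. Say that $\Gamma_j$ *excludes* a net point $z$ if $\langle\Gamma_j,z\rangle>(1+\eta/6)s$ and $|\Gamma_j|\le2\sqrt n$. In that case $S$ misses the $1/n$-neighbourhood of $z$, since $\eta s\ge1$.

The function $e^{s^2/2}\Psi(s)$ is decreasing. So $\Gamma_j$ excludes $z$ with probability at least
$$\Psi((1-\eta/8)s)-e^{-n/2}\ \ge\ \frac{e^{\eta s^2/16}}{4m}-e^{-n/2}\ \ge\ \frac{n^2}{m}.$$
Therefore all net points are excluded with probability at least $1-(5n)^ne^{-n^2}>1/2$. In that event the convex set $S$ contains $0$ and misses the sphere, so it lies inside the sphere. ∎

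**Lemma 8.** *Suppose $w\ge1+\eta$ and $G_w(\mu,\nu)\ge1/(8n)$. There are an intersection $S$ of at most $e^{\sqrt n}+1$ closed half-spaces and a Borel set $Y$ with*
$$\mu(S)\ge\delta|\mu|,\qquad \nu(Y)\ge\delta|\nu|,\qquad \langle x,y\rangle>0\ \text{ on }S\times Y.$$

*Proof.* We may assume $w=1+\eta$. Put $\varepsilon=1/(32n)$, and let $a,b$ be the means. Choose $T$ so that $u=T(x-a)$ and $v=T^{-\top}(y-b)$ satisfy
$$c-\tfrac w2\big(\mathbb E|u|^2+\mathbb E|v|^2\big)\ge3\varepsilon.$$
Define
$$\varphi(x)=\langle x,b\rangle-\tfrac w2|u|^2,\qquad \psi(y)=\langle a,y\rangle-\tfrac12|v|^2 .$$
Both functions are at most $1$ on $\mathbb B$. Their means $\bar\varphi,\bar\psi$ are nonnegative and satisfy $\bar\varphi+\bar\psi-c\ge3\varepsilon$. By Markov's inequality for $1-\varphi$ and $1-\psi$, the sets $\{\varphi>\bar\varphi-\varepsilon\}$ and $Y=\{\psi>\bar\psi-\varepsilon\}$ each have probability at least $\varepsilon/2$.

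By pigeonholing, for some $s$ the set
$$X=\{\varphi>\bar\varphi-\varepsilon,\ \ s\le\langle x,b\rangle\le s+\varepsilon\}$$
has probability at least $\varepsilon^2/4$. On $X$ we have $\frac w2|u|^2<R$, where $R=s+2\varepsilon-\bar\varphi$.

Apply Lemma 7 to the law of $\sqrt{w/(2R)}\,u$ on $X$. It gives a polyhedron that contains half the mass of $X$ and on which $|u|^2/2\le R$. Let $S$ be its intersection with $\{\langle x,b\rangle\ge s\}$. Then $S$ has probability at least $\varepsilon^2/8\ge\delta$. On $S\times Y$,
$$\langle x,y\rangle=\langle u,v\rangle+\langle x,b\rangle+\langle a,y\rangle-c\ \ge\ s-R+\psi(y)-c\ >\ \bar\varphi+\bar\psi-c-3\varepsilon\ \ge0.\qquad∎$$

## 4. The splitting step

### Stochastic localization

Let $\mu$ be a probability measure, and let $u$ be a map to $\mathbb R^n$ with $|u|\le1$ almost everywhere. Let $\tau>0$, and let $W$ be a standard Brownian motion in $\mathbb R^n$. Define
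$$Z_t(\theta)=\int e^{\langle\theta,u\rangle-\tau t|u|^2/2}d\mu,\qquad d\theta_t=\tau\nabla\log Z_t(\theta_t)\,dt+\sqrt\tau\,dW_t,\qquad\theta_0=0.$$
The drift is bounded and Lipschitz, so there is a unique strong solution. Put
$$f_t=\frac{e^{\langle\theta_t,u\rangle-\tau t|u|^2/2}}{Z_t(\theta_t)},\qquad\mu_t=f_t\mu.$$
Let $a_t$ and $A_t$ be the mean and covariance of $u$ under $\mu_t$. Itô's formula gives $df_t=\sqrt\tau f_t\langle u-a_t,dW_t\rangle$. Hence
$$\mathbb Ef_t=1,\qquad da_t=\sqrt\tau A_t\,dW_t.\tag{2}$$

We also need the following bound for $0\le t\le1$:
$$\mathbb E\,\mu_t\Big\{\log f_t>\frac\tau2+\sqrt{2\tau\log(1/\delta)}+\log(1/\delta)\Big\}\le2\delta.\tag{3}$$
By Girsanov's theorem, for $t>0$ the law of $\theta_t$ has density $Z_t$ with respect to $N(0,\tau tI)$. In particular, $\mathbb P(Z_t(\theta_t)<\delta)\le\delta$. It also follows that, if $X$ is drawn from $\mu_t$, then $\theta_t=\tau t\,u(X)+\sqrt{\tau t}\,\Gamma$ with $\Gamma$ standard Gaussian and independent of $X$. Thus
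$$\log f_t(X)=\tfrac12\tau t|u(X)|^2+\sqrt{\tau t}\,\langle\Gamma,u(X)\rangle-\log Z_t(\theta_t),$$
and (3) follows from the Gaussian tail bound.

The next lemma turns a random density into an exact finite decomposition.

**Lemma 9.** *Let $f$ be a random probability density with respect to a probability measure $\mu$. Suppose $\mathbb Ef=1$ and $\mathbb E\int f1_{\{f>D\}}d\mu\le2\delta$. Let $f_1,\dots,f_M$ be independent copies of $f$, with $M\ge D/\delta^2$. There are probability densities $\tilde f_j$, depending on these copies, such that*
$$\tilde f_j\le D+1/\delta,\qquad\frac1M\sum_j\tilde f_j=1,\qquad \mathbb E\,\frac1M\sum_j\|\tilde f_j-f_j\|_{L^1(\mu)}\le8\delta.$$

*Proof.* Let $f_j^*=f_j1_{\{f_j\le D\}}$, and let $\bar f$ be the average of these functions. Pointwise, $\mathbb E\bar f\le1$ and $\operatorname{Var}\bar f\le D/M\le\delta^2$. Hence $\mathbb E\int\min(\bar f,1)\,d\mu\ge1-3\delta$. Put
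$$f_j^0=\frac{(1-\delta)f_j^*}{\max(1,\bar f)},\qquad r=1-\frac1M\sum_j f_j^0,\qquad e_j=1-\int f_j^0\,d\mu.$$
Then $R=\int r\,d\mu$ is the average of the $e_j$. It satisfies $R\ge\delta$ and $\mathbb ER\le4\delta$.

The densities $\tilde f_j=f_j^0+e_jr/R$ have the first two properties. Since $f_j^0\le\min(f_j,\tilde f_j)$, we have $\|\tilde f_j-f_j\|_1\le2e_j$, which gives the third. ∎

### The dichotomy

**Proposition 10.** *Let $0<q\le p$, $0<w\le1+\eta$, and $g=G_w(\mu,\nu)\ge1/(8n)$. Put*
$$M=\lceil e^{np/2+\rho}\rceil,\qquad D=e^{nq/2+\rho},\qquad w'=e^{(p+q)/2}\big(w+\sqrt{pq}\big).$$
*At least one of the following holds.*

**(a)** *Some $e^{-\sqrt n}$-subpair has $G_{(1+\eta)w}\ge g-O(\delta)$.*

**(b)** *There are a diagram $C_1,\dots,C_M$ of $V$, a set $J$ of at least $\delta M$ indices, and subpairs $(\mu_j,\nu_j)_{j\in J}$ with $G_{w'}(\mu_j,\nu_j)\ge g-O(\delta)$ and*
$$\mu_j\le\mu|_{C_j},\qquad|\mu_j|\ge\frac{\delta^3|\mu|}M,\qquad|\nu_j|\ge\frac{\delta^3|\nu|}D,\qquad\sum_{j\in J}\nu_j\le\frac MD\,\nu.$$

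*Proof.* Pass to the subpair given by Lemma 6, normalize it, and call it $(\mu,\nu)$ again. This accounts for the factors $\delta^3$. With $c_0=c(\mu,\nu)$, we have $c_0-w\gamma\ge g-14\delta$.

Localize $(\mu,u)$ and $(\nu,v)$ with the **same** Brownian motion, at the respective rates
$$\tau_1=\frac{np}{1-4\eta},\qquad\tau_2=\frac{nq}{1-4\eta}.$$
Write $\mu_t=f_t\mu$ and $\nu_t=f'_t\nu$. Let $A_t,B_t$ be the covariances of $u,v$, and let $F_t=F(A_t,B_t)$. Then $F(\mu_t,\nu_t)=\gamma F_t$.

Put $D_1=e^{(np+\rho)/2}$ and $D_2=e^{(nq+\rho)/2}$. We have $\tau_1=np+O(n^{1/4})$, $\tau_2=nq+O(n^{1/4})$ and $\sqrt{\tau_i\log(1/\delta)}=o(\rho)$. So (3) gives
$$\mathbb E\,\mu_t\{f_t>D_1\}\le2\delta,\qquad\mathbb E\,\nu_t\{f'_t>D_2\}\le2\delta\qquad(0\le t\le1).\tag{4}$$

The kernel $\langle x,y\rangle-\gamma\langle u(x),v(y)\rangle$ is a function of $x$ plus a function of $y$. Therefore (2) gives
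$$\mathbb E\,c(\mu_t,\nu_t)=c_0+\gamma\sqrt{\tau_1\tau_2}\int_0^t\mathbb E\operatorname{tr}(A_sB_s)\,ds\ \ge\ c_0.\tag{5}$$

**Case 1: $\mathbb EF_t<1-\eta$ for some $t\in[0,1]$.** By (5),
$$\mathbb E\,G_{(1+\eta)w}(\mu_t,\nu_t)\ge c_0-w\gamma.$$
Let $\varepsilon=\mu_t\{f_t>D_1\}+\nu_t\{f'_t>D_2\}$. By (4), some outcome satisfies
$$G_{(1+\eta)w}(\mu_t,\nu_t)-6\varepsilon\ge g-O(\delta)>0.$$
In particular, $\varepsilon<1/6$.

Restrict $\mu_t$ to $\{f_t\le D_1\}$ and $\nu_t$ to $\{f_t'\le D_2\}$. This changes $c$ by at most $2\varepsilon$. The new covariances are at most $(1-\varepsilon)^{-1}$ times the old ones, so $F$ increases by at most $2\varepsilon$. The margin therefore drops by at most $6\varepsilon$.

Dividing the restricted measures by $D_1$ and $D_2$ gives a subpair. Since $\delta^3/(2D_1)\ge e^{-\sqrt n}$, alternative (a) holds.

**Case 2: $\mathbb EF_t\ge1-\eta$ for all $t\in[0,1]$.** By (1) and $\operatorname{tr}B_t\le1$,
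$$n\operatorname{tr}(A_tB_t)\ge F_t^2,\qquad n\operatorname{tr}A_t^2\ge(\operatorname{tr}A_t)^2\ge F_t^4.$$
The second bound also holds for $B_t$. By Jensen's inequality, each of $\operatorname{tr}(A_tB_t)$, $\operatorname{tr}A_t^2$ and $\operatorname{tr}B_t^2$ has expectation at least $(1-4\eta)/n$.

Write $\operatorname{Var}u$ for the trace of the covariance of $u$. At time $t=1$, equations (2) and (5) give
$$\mathbb E\,c\ge c_0+\gamma\sqrt{pq},\qquad\mathbb E\operatorname{Var}u\le1-p,\qquad\mathbb E\operatorname{Var}v\le1-q.$$
For probability measures $\mu'\ll\mu$ and $\nu'\ll\nu$, define
$$\Phi(\mu',\nu')=c(\mu',\nu')-\frac{w'\gamma}2\big(\operatorname{Var}_{\mu'}u+\operatorname{Var}_{\nu'}v\big).$$
By the definition of $F$, we have $\Phi\le G_{w'}$. At time $1$,
$$\mathbb E\,\Phi\ \ge\ c_0+\gamma\sqrt{pq}-w'\gamma\Big(1-\frac{p+q}2\Big)\ \ge\ c_0-w\gamma\ \ge\ g-14\delta.$$

*Making the decomposition finite.* Take $M$ independent copies of $(f_1,f'_1)$ and apply Lemma 9 to each coordinate. This is allowed because $M\ge D_1/\delta^2\ge D_2/\delta^2$. Also $D\ge D_2+1/\delta$, and $\Phi$ is $O(1)$-Lipschitz in total variation. Some outcome therefore gives probability measures $\tilde\mu_j,\tilde\nu_j$ with
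$$\frac1M\sum_j\tilde\mu_j=\mu,\qquad\frac1M\sum_j\tilde\nu_j=\nu,\qquad\tilde\nu_j\le D\nu,\qquad\frac1M\sum_j\Phi(\tilde\mu_j,\tilde\nu_j)\ge g-O(\delta).$$

*Making the decomposition convex.* Put $b_j=\int y\,d\tilde\nu_j$ and $\bar u_j=\int u\,d\tilde\mu_j$. Define affine functions
$$\ell_j(x)=\langle x,b_j\rangle+w'\gamma\big(\langle u(x),\bar u_j\rangle-\tfrac12|\bar u_j|^2\big).$$
Since $\operatorname{Var}_{\mu'}u\le\int|u-\bar u_j|^2d\mu'$, we have
$$\Phi(\mu',\tilde\nu_j)\ge\int\ell_j\,d\mu'-\frac{w'\gamma}2\Big(\int|u|^2d\mu'+\operatorname{Var}_{\tilde\nu_j}v\Big),\tag{6}$$
with equality when $\mu'=\tilde\mu_j$.

Choose affine functions $\hat\ell_j$ within $\delta$ of $\ell_j$ on $\mathbb B$, with distinct linear parts on $V$. By Lemma 5(1), there is $h$ such that the diagram of the functions $\hat\ell_j+h_j$ has cells $C_j$ of measure $1/M$. Put $\hat\mu_j=M\mu|_{C_j}$. Then
$$\frac1M\sum_j\int(\hat\ell_j+h_j)\,d\hat\mu_j=\int\max_j(\hat\ell_j+h_j)\,d\mu\ \ge\ \frac1M\sum_j\int(\hat\ell_j+h_j)\,d\tilde\mu_j.$$
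The constants $h_j$ cancel. Both families average to $\mu$, so the averages of the terms $\int|u|^2$ in (6) also agree. Consequently,
$$\frac1M\sum_jG_{w'}(\hat\mu_j,\tilde\nu_j)\ \ge\ \frac1M\sum_j\Phi(\tilde\mu_j,\tilde\nu_j)-2\delta\ \ge\ g-O(\delta).$$

Let $J$ be the set of indices whose term on the left is at least the average minus $\delta$. All terms are at most $1$ and the average exceeds $\delta$, so $|J|\ge\delta M$. The measures $\mu|_{C_j}$ and $\tilde\nu_j/D$ now give (b). ∎

## 5. A partition for a random hyperplane

**Proposition 11.** *There is an absolute constant $C_1$ with the following property. Put $\Lambda=\exp(C_1n^{3/4}\log^2n)$. Let $\eta\le P\le1/2$, and let $N\ge\Lambda P^{-n/2}$ be an integer. Let $\mu$ be a diffuse probability measure on $\mathbb R^d$, and let $\nu$ be a finitely supported probability measure on hyperplanes.*

*Then $\mu$ has an equipartition into $N$ cells such that, with $\nu$-probability at least $1/\Lambda$, a hyperplane avoids at least $(1-P)^{n/2}N/\Lambda$ cells.*

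*Proof.* **Step 1: the initial pair.** Take $T$ and $\xi$ from Lemma 4. Write each hyperplane as $\{x:\langle\xi(x),y\rangle=0\}$ with $|y|=1$.

For some coordinate $i$, the hyperplanes with $|y_i|\ge n^{-1/2}$ have mass at least $1/n$. Orient them so that $y_i>0$, and let $\nu_0$ be the resulting unnormalized measure on their normal vectors. Its mean $b$ satisfies $|b|\ge n^{-1/2}$. Put $e=b/|b|$.

Since $\int\langle\xi,e\rangle^2d\mu=1/n$, we have $\mu\{\langle\xi,e\rangle^2\ge1/(2n)\}\ge1/(2n)$. After reversing all orientations if necessary, the set
$$U=\{\langle\xi,e\rangle\ge(2n)^{-1/2}\}$$
has measure at least $1/(4n)$.

Let $\ell(x)=\langle T(x,1),e\rangle$. Choose a closed half-space $K\subset\{\ell>0\}$ whose measure is the largest multiple of $1/N$ strictly below $\mu\{\ell>0\}$. Consider the projective map
$$\pi(x)=\frac{T(x,1)}{\sqrt{2n}\,\ell(x)}$$
from $K$ to $V=\{z:\langle z,e\rangle=(2n)^{-1/2}\}$. It sends $K\cap U$ into $\mathbb B$.

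Let $\lambda$ and $\mu_0$ be the images of $\mu|_K$ and $\mu|_{K\cap U}$. They are diffuse on $V$, with $\mu_0\le\lambda$ and $|\mu_0|\ge1/(8n)$. Moreover, $c(\mu_0,\nu_0)=|b|/\sqrt{2n}\ge1/(2n)$. Hence
$$G_{1/(4n)}(\mu_0,\nu_0)\ge1/(4n).$$

**Step 2: the schedule.** Put $\kappa=P/(1-P)\le1$, and define
$$P_i=e^{-ip},\qquad Q_i=1-\kappa(1-P_i),\qquad q_i=\log\frac{Q_i}{Q_{i+1}},\qquad w_i=\frac{\sqrt\kappa\,(1-P_i)}{\sqrt{P_iQ_i}}.$$
Then $0<q_i\le p$. Let $L$ be least with $P_L\le e^{-2\eta}P$. We have $L\le\sqrt n\log n$, and
$$P_L\ge e^{-3\eta}P,\qquad e^{-3\eta}(1-P)\le Q_L\le1-P,\qquad w_L\ge e^\eta\ge1+\eta.$$
Also,
$$\sqrt{pP_i\,q_iQ_i}\ \ge\ \sqrt{(P_i-P_{i+1})(Q_i-Q_{i+1})}=\sqrt\kappa\,(P_i-P_{i+1}).$$
This implies
$$e^{(p+q_i)/2}\big(w_i+\sqrt{pq_i}\big)\ge w_{i+1}.\tag{7}$$

Let $M$ be as in Proposition 10, and put $\Delta_i=\prod_{j<i}e^{nq_j/2+\rho}$. The products telescope, giving
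$$M^L\le P^{-n/2}e^{O(n^{3/4}\log^2n)},\qquad\Delta_L\le(1-P)^{-n/2}e^{O(n^{3/4}\log^2n)}.\tag{8}$$

**Step 3: the tree.** We build a tree in which each node carries a pair and a parameter $w$. The root carries $(\mu_0,\nu_0)$ and $w=1/(4n)$. A node with $w\ge1+\eta$ is a leaf. At any other node, of depth $i$, apply Proposition 10 with $q=q_i$.

- In case (a), replace the pair by the subpair and $w$ by $(1+\eta)w$. Then examine the same node again.
- In case (b), create one child for each $j\in J$, carrying $(\mu_j,\nu_j)$ and $w'$.

By (7), $w\ge w_i$ at depth $i$, so the depth is at most $L$. The parameter $w$ never decreases, so case (a) occurs at most $2n^{1/4}\log n$ times along a branch. Each branch thus has fewer than $n$ steps. The margin stays above $1/(4n)-O(n\delta)\ge1/(8n)$, which justifies every application of the proposition.

For a node $z$, let $i(z)$ be its depth and let $C_z$ be the intersection of the diagram cells along its branch. At a leaf $z$, with pair $(\mu_z,\nu_z)$, take $S_z$ and $Y_z$ from Lemma 8. Multiplying the losses along a branch, we find $\Lambda_0=e^{O(n^{3/4}\log n)}$ such that every leaf satisfies
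$$\lambda(C_z\cap S_z)\ge\frac{M^{-i(z)}}{\Lambda_0},\qquad\nu_z(Y_z)\ge\frac1{\Lambda_0\Delta_{i(z)}}.\tag{9}$$
We may also assume $\delta^L\ge1/\Lambda_0$. Induction on the tree, using $|J|\ge\delta M$ and the last inequality in (b), gives
$$\sum_{z\text{ leaf}}M^{-i(z)}\ge\frac1{\Lambda_0},\qquad\sum_{z\text{ leaf}}M^{-i(z)}\Delta_{i(z)}\,\nu_z\le\nu_0.\tag{10}$$

**Step 4: exact masses.** By (8), we can choose $C_1$ so large that
$$\frac{LM+e^{\sqrt n}+1}N\le\frac{M^{-L}}{2\Lambda_0}.\tag{11}$$
Call a polyhedron in $V$ *integral* if its $\lambda$-mass is a positive multiple of $1/N$. We assign an integral polyhedron $R_z$ to every node, starting with $V$ at the root.

At an internal node $z$, apply Lemma 5(2) to its diagram and to $\lambda|_{R_z}$. This splits $R_z$ into integral polyhedra. Each child receives the polyhedron with its index, and the others are set aside. Inductively,
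$$\lambda(C_z\setminus R_z)\le i(z)M/N.$$
By (9) and (11), no node receives an empty polyhedron.

At a leaf $z$, treat the affine inequalities $\phi\ge0$ defining $S_z$ one at a time. Those that are constant on $V$ hold on $V$ and can be skipped. For each of the others, cut off the part $\{\phi\le s\}$ of the current polyhedron and set it aside. Here $s>0$ is chosen so that this part has as its mass the least multiple of $1/N$ strictly above the mass of the part $\{\phi<0\}$.

Each cut removes at most $1/N$ of the mass of $S_z$. By (9) and (11), all the cuts are possible, and they leave an integral polyhedron $R_z^*\subset S_z$ with
$$\lambda(R_z^*)\ge\frac{M^{-i(z)}}{2\Lambda_0}.\tag{12}$$

The polyhedra $R_z^*$ and the pieces set aside partition $V$. Their preimages in $K$ are convex, because $\pi$ is projective. Together with the closure of $\mathbb R^d\setminus K$, they form a convex partition of $\mathbb R^d$ whose masses are positive multiples of $1/N$. Slice each cell by parallel hyperplanes into cells of mass $1/N$.

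If $y\in Y_z$, the hyperplane with normal $y$ misses $\pi^{-1}(R_z^*)$. It therefore avoids all the cells inside that set.

**Step 5: counting.** Define
$$\chi=\sum_{z\text{ leaf}}M^{-i(z)}\Delta_{i(z)}\,1_{Y_z}\frac{d\nu_z}{d\nu_0}.$$
By (9) and (10), $0\le\chi\le1$ and $\int\chi\,d\nu_0\ge\Lambda_0^{-2}$. So $\chi\ge\frac12\Lambda_0^{-2}$ on a set of $\nu_0$-mass at least $\frac12\Lambda_0^{-2}$.

Take $y$ in this set. Since $\nu_z\le\nu_0$ and $\Delta_{i(z)}\le\Delta_L$, (12) shows that the cells avoided by its hyperplane have total mass at least
$$\sum_{z:\,y\in Y_z}\frac{M^{-i(z)}}{2\Lambda_0}\ \ge\ \frac{\chi(y)}{2\Lambda_0\Delta_L}\ \ge\ \frac1{4\Lambda_0^3\Delta_L}.$$
By (8), the proposition follows for $C_1$ large enough. ∎

## 6. Proofs of Theorem 1 and Corollary 2

We use the following description of an equipartition of a diffuse measure. Separate cells $i$ and $j$ by an affine function $\ell_{ij}=-\ell_{ji}$ whose coefficient vector has norm one. Then cell $i$ equals the polyhedron $\bigcap_{j\neq i}\{\ell_{ij}\ge0\}$. Indeed, this polyhedron contains cell $i$, and its interior misses all the other cells.

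### The upper bound

Let $n$ be large, and fix $P\in[\eta,1/2]$. Put
$$N_0=\lceil\Lambda P^{-n/2}\rceil,\qquad k_0=(1-P)^{n/2}N_0/\Lambda,\qquad R=\lceil n^4\Lambda\rceil,\qquad N_1=RN_0.$$
Say that a partition *serves* a hyperplane if that hyperplane avoids at least $k_0$ of its cells.

**Finitely many hyperplanes.** Let $\mathcal H$ be a finite set of hyperplanes. Cut $\mathbb R^d$ into $R$ parallel slabs of equal measure, and let $\mu^r$ be the normalized restriction of $\mu$ to slab $r$.

By Proposition 11 and the minimax theorem, there is a random $N_0$-cell equipartition $\Pi_r$ of $\mu^r$ that serves each $H\in\mathcal H$ with probability at least $1/\Lambda$. The game is finite, since only the set of hyperplanes served matters. Take the $\Pi_r$ independent, and let $\Pi'_r$ be independent copies.

Let $\mathcal E$ be the event that some $H\in\mathcal H$ is served by no $\Pi_r$. Let $\mathcal E'$ be the event that some $H\in\mathcal H$ is served by no $\Pi_r$ and by at least $n^4/2$ of the $\Pi_r'$. For fixed $H$, the number of $\Pi'_r$ serving $H$ has mean at least $n^4$ and variance at most its mean. Chebyshev's inequality gives $\mathbb P(\mathcal E)\le2\mathbb P(\mathcal E')$.

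Condition on the unordered pairs $\{\Pi_r,\Pi_r'\}$. The closed cone in $\mathbb R^n$ over any cell is defined by $N_0$ inequalities, so it has $N_0^{O(n)}$ generators. Whether $H$ avoids the cell depends only on the signs of its linear form on these generators.

Since $\log N_0=O(n\log n)$, all the cells together have $m=e^{O(n^2\log n)}$ generators. Linear forms have at most $(2m+1)^n=e^{O(n^3\log n)}$ sign patterns on them. Each pair is ordered by an independent fair coin, so a given pattern witnesses $\mathcal E'$ with probability at most $2^{-n^4/2}$. Thus
$$\mathbb P(\mathcal E)\le2\,e^{O(n^3\log n)}\,2^{-n^4/2}<1.$$
Choose an outcome outside $\mathcal E$, and intersect the cells of $\Pi_r$ with slab $r$. This gives an $N_1$-cell equipartition of $\mu$ that serves all of $\mathcal H$.

**All hyperplanes.** Apply this to the initial segments of a dense sequence of hyperplanes. Pass to a subsequence along which all the functions $\ell_{ij}$ converge. The limiting polyhedra cover $\mathbb R^d$ and have disjoint interiors. Each has measure $1/N_1$ by dominated convergence, since $\mu$ is diffuse.

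Suppose a hyperplane met the interiors of more than $N_1-k_0$ limiting cells. Then so would a member of the dense sequence. That member would meet the interiors of the corresponding cells in all sufficiently late partitions, a contradiction. So the limit serves every hyperplane.

**All large $N$.** Let $N\ge N_1$ and $s=\lfloor N/N_1\rfloor$. Apply the above to the restriction of $\mu$ to a half-space of measure $sN_1/N$, or to the whole space if $sN_1=N$. Slice each cell into $s$ equal parts, and slice the complementary half-space into parts of measure $1/N$. Every hyperplane then avoids at least
$$sk_0\ge\frac{(1-P)^{n/2}N}{2R\Lambda}$$
cells.

Given $k$, put $N_*=(1+k^{2/d})^{d/2}$ and $P=\max\{\eta,(1+k^{2/d})^{-1}\}$. Checking the two cases gives
$$P^{-n/2}\le n^{1/8}N_*,\qquad k(1-P)^{-n/2}\le2e^{\eta n}N_*.$$
So, for $C$ large enough, $N\ge\Lambda_dN_*$ implies both $N\ge N_1$ and $sk_0\ge k$.

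For the finitely many remaining dimensions, start from the Yao–Yao theorem for diffuse measures [L]. The same slicing works for all $N\ge2^dk$, and we enlarge $C$.

### The lower bound

We follow [RS]. Let $\sigma$ be the uniform probability measure on $S^d$, and let $\mu$ be the central projection of the uniform probability measure on a hemisphere. A cap of angular radius $\theta\le\pi/2$ has measure at most $\frac12\sin^d\theta$. This follows by substituting $\sin\phi=u\sin\theta$ in $\int_0^\theta\sin^{d-1}\phi\,d\phi$.

Each cell of an $N$-cell equipartition spans a cone of $\sigma$-measure $1/(2N)$. Let $\theta$ be the radius of a cap of that measure, so that $1/N\le\sin^d\theta$. By the spherical isoperimetric inequality, the dual cone has at most the measure of a cap of radius $\pi/2-\theta$.

A uniformly random hyperplane therefore avoids the cell with probability at most $\cos^d\theta$. If every hyperplane avoids $k$ cells, then $k/N\le\cos^d\theta$. Hence $N^{-2/d}+(k/N)^{2/d}\le1$, which is the lower bound. ∎

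### Proof of Corollary 2

By symmetry, assume $\alpha\le\beta$. Choose $\varepsilon>0$ so that no inner product lies in $[-\varepsilon,0)$. To each $y\neq0$ in $Y$ associate the hyperplane $\{\langle\cdot,y\rangle=-\varepsilon\}$. A vector $y=0$ counts as having every cell on its positive side. Let $\mu$ be the average of the uniform measures on balls around the points of $X$, so small that they miss these hyperplanes.

For $k=\lceil\beta/\alpha\rceil$ we have $(1+k^{2/d})^{d/2}\le2/\alpha$. So Theorem 1 applies with some $N\le3\Lambda_d/\alpha$. Some cell is avoided for a fraction at least $k/N\ge\beta/(3\Lambda_d)$ of $Y$. For at least half of these $y$, the function $\langle\cdot,y\rangle+\varepsilon$ has the same sign on the interior of the cell. Let $Y'$ consist of those vectors. Let $X'$ consist of the points whose balls meet that interior. Then $|X'|\ge|X|/N$. ∎

## 7. Proof of Theorem 3

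Here $n=d+1$ is arbitrary, and $\omega_m$ denotes the volume of the unit ball in $\mathbb R^m$. Recall that $\omega_m\le(2\pi e/m)^{m/2}$.

We use the following theorem of Gurvits [G]. *If $A_1,\dots,A_n$ are positive semidefinite $n\times n$ matrices with $\operatorname{tr}A_i=1$ and $\sum A_i=I$, then the coefficient of $t_1\cdots t_n$ in $\det(\sum t_iA_i)$ is at least $n!/n^n$.*

### The lower bound

First let $\mu_1,\dots,\mu_n$ be diffuse probability measures on $\mathbb R^d$. Apply Lemma 4 to their average, and let $\sigma_i$ be the image of $\mu_i$ under $\xi$. Draw $x_i\sim\sigma_i$ independently, and let $A$ be the matrix with columns $x_i$.

The matrices $\mathbb E\,x_ix_i^\top$ satisfy the hypotheses of Gurvits's theorem. The coefficient in that theorem is multilinear, and for the matrices $x_ix_i^\top$ it equals $(\det A)^2$. Hence $\mathbb E(\det A)^2\ge\Delta$, where $\Delta=e^{-n}$. Since $|\det A|\le1$,
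$$\mathbb P(|\det A|\ge\Delta)\ge\Delta-\Delta^2\ge\Delta/2.\tag{13}$$

Fix $i$, and condition on the vectors $x_j$ with $j\ne i$. Suppose they span $(n-1)$-dimensional volume at least $\Delta$, as they do whenever $|\det A|\ge\Delta$. Let $z_i$ be their normalized cross product. Tile $\mathbb R^n$ by the lattice translates of the half-open parallelepiped with edges
$$\frac{x_j}{6n}\quad(j\neq i),\qquad\frac{\Delta z_i}{6n}.$$
A tile has diameter less than $1$ and volume at least $(6n)^{-n}\Delta^2$. So the number of tiles meeting the unit sphere is at most
$$m=2^n\omega_n(6n)^n\Delta^{-2}\le(O(n))^{n/2}.$$

The tiling does not depend on $x_i$. Therefore the tile $Q_i$ containing $x_i$ has $\sigma_i(Q_i)<\Delta/(4nm)$ with conditional probability at most $\Delta/(4n)$. By (13) and a union bound, some outcome satisfies
$$|\det A|\ge\Delta,\qquad\sigma_i(Q_i)\ge\frac\Delta{4nm}\ge(Cd)^{-d/2}\quad\text{for all }i.$$

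Fix this outcome. Take any $x_i'\in Q_i$, and write the matrix with columns $x_i'$ as $A'=A(I+E)$. By Cramer's rule, the entries of $A^{-1}z_i$ have absolute value at most $1/\Delta$. So the entries of $E$ have absolute value at most $1/(3n)$.

Let $\mathbf 1$ be the all-ones vector. By the Neumann series, every entry of $(I+E)^{-1}\mathbf 1$ is at least $1/2$. Thus the fixed vector
$$A\mathbf 1=A'(I+E)^{-1}\mathbf 1$$
is a positive combination of $x_1',\dots,x_n'$. Write $T^{-1}A\mathbf 1$ as a positive multiple of $(o,1)$. Then $o$ lies in every rainbow simplex of the sets $\xi^{-1}(Q_i)$. Since $\det(I+E)>0$, these simplices also have the same orientation.

Now let the $X_i$ be finite sets. Let $\mu_i$ be the average of the uniform measures on the $\varepsilon$-balls around the points of $X_i$. Let $Y_i$ consist of the points whose balls meet $\xi^{-1}(Q_i)$. Then $|Y_i|\ge(Cd)^{-d/2}|X_i|$, and $o$ is within $\varepsilon$ of every rainbow simplex of the $Y_i$. Let $\varepsilon\to0$ along a sequence on which the $Y_i$ are constant and $o$ converges. This proves the lower bound.

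If the $X_i$ are disjoint and their union is in general position, small perturbations preserve orientations. This gives the same-type statement in the introduction.

### The upper bound

As in [KKPPT], we use points spread uniformly in a ball. Take every $X_i=\mathbb B\cap\varepsilon\mathbb Z^d$. Suppose that all rainbow simplices of the subsets $Y_i$ contain a point $o$, and put $K_i=\operatorname{conv}Y_i$. As $\varepsilon\to0$, uniformly in $Y_i$,
$$|Y_i|/|X_i|\le\operatorname{vol}(K_i)/\omega_d+o(1).$$
It suffices to bound the smallest volume, so assume that all the volumes are positive.

No hyperplane meets the interiors of all the $K_i$. Otherwise each of its two open sides would contain a rainbow simplex, and $o$ would lie in both sides.

For $x\in K_i$, the average volume of $(K_i-x)\cap(x-K_i)$ is $2^{-d}\operatorname{vol}K_i$. Choose $x_i$ for which this symmetric body, denoted $Z_i$, has at least that volume. Then $x_i$ is interior to $K_i$. By Hadamard's inequality, the set
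$$\Omega=\{\theta:\ |\langle\theta,x_i-x_n\rangle|\le1\text{ for }1\le i\le d\}$$
has volume at least $1$.

Take a nonzero $\theta\in\Omega$. The hyperplane through $x_n$ with normal $\theta$ misses the interior of $x_i+Z_i$ for some $i\le d$. So $\theta$ belongs to the polar body $Z_i^\circ$. It follows that $\operatorname{vol}Z_i^\circ\ge1/d$ for some $i$.

The Blaschke–Santaló inequality $\operatorname{vol}Z_i\cdot\operatorname{vol}Z_i^\circ\le\omega_d^2$ now gives
$$\operatorname{vol}(K_i)/\omega_d\le d\,2^d\omega_d\le(d/C)^{-d/2}.\qquad∎$$
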